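\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,amsthm}
\usepackage{enumitem}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\EB}{\mathbf{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\hk}{\mathsf{p}}
\newcommand{\SHF}{\mathscr{Z}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\Ho}{\mathcal{H}}
\newcommand{\Go}{\mathcal{G}}
\newcommand{\So}{\mathcal{S}}
\newcommand{\En}{\mathcal{N}}
\newcommand{\Pc}{\mathscr{P}}
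\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The 2D KPZ equation at criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the KPZ equation in two space dimensions, driven by a noise that is white in time and smoothed in space at scale $\e$, with the coupling constant in the critical window. We prove that the height function, shifted by a constant, converges in law as $\e\to0$. The limit is a renormalized logarithm of the critical stochastic heat flow. It is nondegenerate, and it differs from the Edwards--Wilkinson field of the subcritical regime.
The proof has two parts. We apply the resolvent method of \cite{GQT} to four particles with antisymmetric data, and deduce that the ratio of two nearby averages of the Hopf--Cole transform is essentially determined by the nearby noise. We then bound the lower tail of these averages uniformly in $\e$, which allows us to take logarithms.
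\end{abstract}

\maketitle

\section{Introduction and main result}

The subject of this paper is the Kardar--Parisi--Zhang (KPZ) equation, given formally by
\[
\partial_t h=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\sqrt\beta\,\xi,\qquad (t,x)\in\R_+\times\R^d,
\]
with $\xi$ a spacetime white noise. It was proposed in \cite{KPZ} to describe a randomly growing surface, and it also governs the free energy of a directed polymer. For $d=1$ one solves it by the Hopf--Cole transformation: $e^h$ satisfies the multiplicative Stochastic Heat Equation (SHE), whose solution is a positive continuous function \cite{BG}. The dimension $d=2$ is scaling critical, and lies outside the theory of \cite{Hai}.

From now on $d=2$. Take a nonnegative $\varphi\in C_c^\infty(\R^2)$ of integral one, and let $\xi_\e$ be the spatial convolution of $\xi$ with $\varphi_\e:=\e^{-2}\varphi(\cdot/\e)$. Its spatial covariance is $R_\e=\e^{-2}R(\cdot/\e)$, where $R(x):=\int\varphi(x+y)\varphi(y)\dd y$. For a bounded continuous $h_0$, the regularized equation is
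\begin{equation}\label{e.kpz}
\partial_t h_\e=\tfrac12\Delta h_\e+\tfrac12|\nabla h_\e|^2+\sqrt{\beta_\e}\,\xi_\e-\tfrac12\beta_\e R_\e(0),\qquad h_\e(0,\cdot)=h_0 .
\end{equation}
Equivalently, $Z_\e:=e^{h_\e}$ is the It\^o solution of
\begin{equation}\label{e.she}
\partial_t Z_\e=\tfrac12\Delta Z_\e+\sqrt{\beta_\e}\,\xi_\e Z_\e,\qquad Z_\e(0,\cdot)=f:=e^{h_0}.
\end{equation}

With $\beta_\e=\beta_0/|\log\e|$, there is a transition at $\beta_0=2\pi$ \cite{CSZ17}, and below it the KPZ equation is well understood. For small $\beta_0$, the field $\beta_\e^{-1/2}(h_\e-\E h_\e)$ was shown to be tight in \cite{CD}, and to converge to the Gaussian Edwards--Wilkinson (EW) field in \cite{Gu}. The work \cite{CSZ20} proved this convergence for all $\beta_0<2\pi$. The variance of the limit blows up as $\beta_0\uparrow2\pi$.

We are concerned with the critical window. Fix $\vartheta\in\R$ and set
\begin{equation}\label{e.beta}
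\beta_\e:=\frac{2\pi}{|\log\e|}\Big(1+\frac{\vartheta}{|\log\e|}\Big).
\end{equation}
In this window the second moment of $Z_\e$ was analyzed in \cite{BC}, and all moments in \cite{GQT}. The limiting object, the Stochastic Heat Flow (SHF), was constructed from discrete polymers in \cite{CSZ23}. For \eqref{e.she} we will use the following result of \cite{Tsai}. Let $Z_{\e;0,t}(y,x)$ be the fundamental solution, and let $\hk_t$ be the kernel of $e^{t\Delta/2}$. For any $t_1,\ldots,t_k>0$, the measures $Z_{\e;0,t_i}(y,x)\dd y\dd x$ converge jointly in law, in the vague topology on $\R^4$, to random measures $\SHF_{0,t_i}$ with mean $\hk_{t_i}(x-y)\dd y\dd x$. The law of the limit depends on $(\varphi,\vartheta)$ only through one real parameter.

This does not settle the behavior of $h_\e$. The SHF is singular with respect to the Lebesgue measure \cite{CSZ25}, so it has no density whose logarithm one could take, and making sense of the critical KPZ equation has been an open problem; see the survey \cite{CSZ24}. The closest results concern the mass that the SHF gives to a ball. This mass is strictly positive \cite{CT,Nak}, and its logarithm is integrable \cite{Nak}. As the radius $\ell$ shrinks, the logarithm of the average obeys a central limit theorem with variance of order $\log\log(1/\ell)$ \cite{GT}. Fractional moments and intermittency at small scales are studied in \cite{BTZ,GN}. To our knowledge, neither the tightness of the centered height function nor the existence of a logarithm of the SHF as a random distribution was known at criticality.

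We prove that $h_\e$ converges, and that its limit is such a logarithm. Some notation is needed. Fix a continuous probability density $\rho$ supported in the unit ball. Put $\rho_\ell:=\ell^{-2}\rho(\cdot/\ell)$, and let $\rho_0$ be the Dirac mass at the origin. Define
\[
\SHF_t(\mathrm{d}x):=\int_{y\in\R^2} f(y)\,\SHF_{0,t}(\mathrm{d}y,\mathrm{d}x),
\qquad
\SHF^\ell_t(x):=\int\rho_\ell(y-x)\,\SHF_t(\mathrm{d}y).
\]
Our renormalization constants are
\begin{equation}\label{e.const}
c_\e:=\E\,h_\e(1,0),\qquad m(\ell):=\E\log\SHF^\ell_1(0),\qquad\text{both computed with }h_0=0 .
\end{equation}
We write $\|\cdot\|_{H^{-\kappa}}$ for the Sobolev norm on $\R^2$, and $H^{-\kappa}_{\mathrm{loc}}$ for the space with seminorms $\|\chi\,\cdot\|_{H^{-\kappa}}$, $\chi\in C_c^\infty(\R^2)$. For a random variable, $\|\cdot\|_q$ is the norm in $L^q(\P)$.

\begin{theorem}\label{t.main}
Let $\beta_\e$ be given by \eqref{e.beta}, let $h_0$ be bounded and continuous, and let $\kappa>0$.
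\begin{enumerate}[label=(\alph*),leftmargin=22pt]
\item For each $t>0$ there is a random element $\hh_t$ of $H^{-\kappa}_{\mathrm{loc}}$, which does not depend on $\rho$, such that
\[
\lim_{\ell\to0}\E\,\big\|\chi\,\big(\log\SHF^\ell_t-m(\ell)-\hh_t\big)\big\|_{H^{-\kappa}}^2=0\qquad\text{for all }\chi\in C_c^\infty(\R^2).
\]
\item For any $t_1,\ldots,t_k>0$, as $\e\to0$,
\[
\big(h_\e(t_i,\cdot)-c_\e,\ Z_\e(t_i,x)\dd x\big)_{i=1}^k\ \Longrightarrow\ \big(\hh_{t_i},\ \SHF_{t_i}\big)_{i=1}^k ,
\]
in the product of the $H^{-\kappa}_{\mathrm{loc}}$ and vague topologies.
\item Let $t>0$, let $\phi\in C_c^\infty(\R^2)$ be nonnegative and not zero, and put $\phi_u:=u^{-2}\phi(\cdot/u)$. Then $\Var\ip{\hh_t}{\phi}>0$, and for every $\gamma>0$,
\[
\E\ip{\hh_t}{\phi_u}^2=O(|\log u|^\gamma)\qquad\text{as }u\to0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The height function is not rescaled, and $c_\e$ depends neither on $t$ nor on $h_0$. In particular $\nabla h_\e$, which solves the stochastic Burgers equation, converges without any renormalization. The EW field tested against $\phi_u$ has variance of order $|\log u|$. Hence, by (c), $\hh_t-\E\hh_t$ is not a multiple of the EW field.
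\end{remark}

\begin{remark}
We expect $\hh_t$ to be non-Gaussian, but do not prove it. We also do not treat unbounded initial data, such as the narrow wedge.
\end{remark}

Theorem~\ref{t.main} follows from an estimate that is uniform in $\e$ and makes no reference to the SHF. For a probability measure $\nu$ on $\R^2$, let $\nu_x$ be its translate by $x$, and set
\begin{equation}\label{e.hnu}
Z_\e(t,\nu):=\int Z_\e(t,y)\,\nu(\mathrm{d}y),\qquad
h^\nu_\e(t,x):=\log Z_\e(t,\nu_x)-m_\e(\nu),
\end{equation}
where $m_\e(\nu):=\E\log Z_\e(1,\nu)$ is computed with $h_0=0$. We abbreviate $h^\ell_\e:=h_\e^{\rho_\ell}$, so that $h^0_\e=h_\e-c_\e$.

\begin{theorem}[Comparison of scales]\label{t.compare}
Fix $T,q\ge1$, $\kappa\in(0,1)$ and $\chi\in C_c^\infty(\R^2)$. There are $\ell_*>0$ and $C<\infty$ such that, whenever $\e\le\ell\le\ell_*$, $0\le\ell'\le\ell$, $\ell\le t\le T$ and $\phi\in L^1\cap L^2$,
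\begin{align}
\big(\E\|\chi\,(h^{\ell'}_\e-h^\ell_\e)(t,\cdot)\|_{H^{-\kappa}}^2\big)^{1/2}&\le C|\log\ell|^{-q},\label{e.cmp1}\\
\big\|\ip{(h^{\ell'}_\e-h^\ell_\e)(t,\cdot)}{\phi}\big\|_2&\le C|\log\ell|^{-q}\|\phi\|_{L^1}+C\ell^{1/5}\|\phi\|_{L^2}.\label{e.cmp2}
\end{align}
\end{theorem}

Here is the mechanism. We show that the ratio of two averages of $Z_\e(t,\cdot)$ at scale $\ell$ hardly changes if the equation is restarted from flat data at time $t-\ell$. The increment $h^{\ell/2}_\e-h^\ell_\e$ is then close to a field with a short range of dependence, which averages out against a test function. Saying that two ratios are close amounts to saying that a $2\times2$ determinant is small. The second moment of this determinant is a four-point correlation function of the SHE, with initial data that are \emph{antisymmetric} in two pairs of variables.

This is where the idea of \cite{GQT} enters. That paper writes the resolvent of the many-particle Hamiltonian in terms of diagonal operators, which gain a logarithm, and off-diagonal operators, which are bounded. It follows that at small scales the resolvent is close in norm to the free one. Antisymmetric solutions of the free heat equation decay faster than positive ones by a power of time, and we show that a power gain survives the interaction (Proposition~\ref{p.det}). To pass from the determinant to logarithms, we need the averages to exceed a small power of $\ell$ with high probability, uniformly in $\e$ (Proposition~\ref{p.tail}).

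\begin{remark}
Section~\ref{s.res} adapts \cite{GQT}, which builds on \cite{DFT,DR}. The use of a Gaussian weight to turn a heat equation into a harmonic oscillator is classical \cite{EK}. Separating the noise near the observation point from the rest is an idea of \cite{CSZ17,CSZ20}. The independent corridors in Lemma~\ref{l.corr} are in the spirit of \cite{Nak}, and the choice of their direction is the averaging argument behind Marstrand's projection theorem.
\end{remark}

\subsection*{Outline}
Section~\ref{s.two} introduces the polymer measures and bounds their second moments. The four-particle resolvent is treated in Section~\ref{s.res}, and applied to determinants in Section~\ref{s.det}. Section~\ref{s.tail} is devoted to the lower tail. We prove Theorem~\ref{t.compare} in Section~\ref{s.cmp} and Theorem~\ref{t.main} in Section~\ref{s.limit}.

\section{Polymer measures and second moments}\label{s.two}

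We fix $T\ge1$, write $\beta=\beta_\e$, and take $\e$ below a threshold that depends only on $\varphi$ and $\vartheta$. Constants $c,C$ may depend on $\varphi,\vartheta,\rho,T,\|h_0\|_\infty$ and on parameters that are indicated or fixed in a statement. They never depend on $\e$, on $\ell$, or on the measures being evolved. We write $\log_\pm w:=\max\{\pm\log w,0\}$.

For a continuous path $X$ in $\R^2$, set
\[
e_s(X):=\exp\Big(\sqrt\beta\int_0^s\xi_\e(s',X_{s'})\dd s'-\tfrac12\beta R_\e(0)s\Big).
\]
These weights have mean one, and
\begin{equation}\label{e.replica}
\E\big[e_s(X^1)\cdots e_s(X^n)\big]=\exp\Big(\beta\sum_{i<j}\int_0^sR_\e(X^i_{s'}-X^j_{s'})\dd s'\Big).
\end{equation}
Let $\EB_\nu$ denote expectation over a Brownian motion $B$ with initial law $\nu$. Define the random measure $\mu^\nu_s$ and its mass by
\[
\mu_s^\nu(g):=\EB_\nu\big[e_s(B)g(B_s)\big],\qquad W^\nu_s:=\mu^\nu_s(1).
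\]
For fixed $t$, replace $\xi(s,\cdot)$ by $\xi(t-s,\cdot)$, which has the same law. The Feynman--Kac formula then reads
\begin{equation}\label{e.FK}
Z_\e(t,\nu)=\mu^\nu_t(f)\qquad\text{for all }\nu .
\end{equation}
All our estimates involve a single $t$, so we may use \eqref{e.FK} freely. The process $\mu^\nu_s$ is strong Markov and linear in $\nu$: given the noise up to a stopping time $s$, the process $\mu^\nu_{s+\cdot}/W^\nu_s$ has the law of $\mu^\pi_\cdot$ with $\pi=\mu^\nu_s/W^\nu_s$.

We measure the roughness of a finite measure $\mu$ by an energy, and attach a length to each probability measure $\nu$:
\[
\En(\mu):=\iint\frac{\mu(\mathrm{d}x)\,\mu(\mathrm{d}y)}{|x-y|+\e},\qquad
r(\nu):=\min\{1,1/\En(\nu)\}\in[\e,1],\qquad a(\nu):=\log\frac1{r(\nu)} .
\]
Let $G_\lambda$ be the kernel of $(\lambda-\Delta)^{-1}$ on $\R^2$. The next lemma is the only place where the value \eqref{e.beta} enters our upper bounds.

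\begin{lemma}\label{l.diag}
There is $\lambda_0\ge3$ such that, for $\lambda_0\le\lambda\le\e^{-2}$,
\[
\beta^{-1}-\|G_\lambda*R_\e\|_\infty\ge\frac{\log\lambda}{8\pi},\qquad
G_\lambda*R_\e(x)\le C\log\Big(1+\frac{\lambda^{-1/2}}{|x|+\e}\Big).
\]
\end{lemma}

\begin{proof}
We have $G_\lambda(x)=\frac1{2\pi}K_0(\sqrt\lambda|x|)$, and the Bessel function satisfies $K_0(u)\le\log_+(1/u)+C$ and $K_0(u)\le C\log(1+1/u)$. Since $\e\sqrt\lambda\le1$, the first bound gives
\[
G_\lambda*R_\e(x)\le\frac1{2\pi}\log\frac1{\e\sqrt\lambda}+\frac1{2\pi}\int R(y)\log_+\frac1{|x/\e-y|}\dd y+C
\le\frac{|\log\e|}{2\pi}-\frac{\log\lambda}{4\pi}+C .
\]
As $\beta^{-1}=|\log\e|/2\pi+O(1)$, the first claim follows. The second follows from the other bound on $K_0$, Jensen's inequality, and $\int R_\e(y)|x-y|^{-1}\dd y\le C/(|x|+\e)$.
\end{proof}

Set $\Gamma_s:=e^{s(\Delta+\beta R_\e)}1-1$, which is nonnegative and increasing in $s$. By \eqref{e.replica},
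$\Var W^\nu_s=\iint\Gamma_s(x-y)\,\nu(\mathrm{d}x)\nu(\mathrm{d}y)$.

\begin{lemma}\label{l.two}
Let $\nu$ be a probability measure.
\begin{enumerate}[label=(\alph*),leftmargin=22pt]
\item For $\e^2\le\tau\le T$ and $s\le\tau$,
\[
\Gamma_s(x)\le\frac{C}{\log(2+1/\tau)}\log\Big(1+\frac{\sqrt\tau}{|x|+\e}\Big),\qquad
\Var W^\nu_s\le C\,\frac{\log(1+\sqrt\tau\,\En(\nu))}{\log(2+1/\tau)} .
\]
\item Let $U$ be uniform on $[1,2]$ and independent of the noise. There is a constant $C_0$ such that, for $\e^2\le\tau\le1/\lambda_0$,
\[
\E\,\En(\mu^\nu_{U\tau})\le\frac{C_0}{\sqrt\tau}\Big(1+\frac{\log(1+\sqrt\tau\,\En(\nu))}{\log(1/\tau)}\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\lambda:=\max\{1/\tau,\lambda_0\}$ and $Qg:=\beta\,G_\lambda*(R_\e g)$. For $g\ge0$, iterating Duhamel's formula gives
\begin{equation}\label{e.neumann}
\int_0^\infty\lambda e^{-\lambda s}\,e^{s(\Delta+\beta R_\e)}g\dd s=\sum_{j\ge0}Q^j(\lambda G_\lambda*g).
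\end{equation}
Since $Q^j1\le\|Q1\|_\infty^{j-1}\,Q1$, Lemma~\ref{l.diag} yields
\begin{equation}\label{e.Psi}
\Psi(x):=\sum_{j\ge1}Q^j1(x)\le\frac{G_\lambda*R_\e(x)}{\beta^{-1}-\|G_\lambda*R_\e\|_\infty}
\le\frac{C}{\log\lambda}\log\Big(1+\frac{\sqrt\tau}{|x|+\e}\Big).
\end{equation}
With $g=1$ in \eqref{e.neumann}, monotonicity gives $\Gamma_s\le e^{\lambda\tau}\Psi\le C\Psi$. This and Jensen's inequality prove (a).

For (b), take $g(x)=(|x|+\e)^{-1}$. By scaling, $\|\lambda G_\lambda*g\|_\infty\le C\sqrt\lambda$, so \eqref{e.neumann} is at most $C\sqrt\lambda\,(1+\Psi)$. By \eqref{e.replica},
\[
\E\,\En(\mu^\nu_s)=\iint \big(e^{s(\Delta+\beta R_\e)}g\big)(x-y)\,\nu(\mathrm{d}x)\nu(\mathrm{d}y).
\]
The density of $U\tau$ is at most $e^2\lambda e^{-\lambda s}$. Now use \eqref{e.Psi} and Jensen's inequality again.
\end{proof}

\section{The four-particle resolvent}\label{s.res}

Write $y=(y_1,\ldots,y_4)\in\R^8$. For a pair $b=\{i,j\}$ of distinct indices, let $V_b$ be multiplication by $R_\e(y_i-y_j)$. On $L^2(\R^8)$ consider
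\[
\Ho_0:=-\tfrac12\Delta_y,\qquad \Ho_\e:=\Ho_0-\beta\sum_bV_b,\qquad \Go:=(\Ho_0+\lambda)^{-1}.
\]
We use the following bound on the off-diagonal operators: for all $\lambda>0$ and $\e\in(0,1)$,
\begin{equation}\label{e.off}
\big\|V_b^{1/2}\,\Go\,V_{b'}^{1/2}\big\|\le C\qquad\text{if }b\ne b' .
\end{equation}
This is \cite[Lemma~5.3]{GQT}, and it rests on an inequality of \cite{DFT}. (The operator written $\phi\,\mathcal S_{\e ij}$ in \cite{GQT} is $V_{\{i,j\}}^{1/2}$ followed by a unitary change of variables.)

\begin{proposition}\label{p.res}
There is $\lambda_1$ such that, for $\lambda_1\le\lambda\le\e^{-2}$, the operator $\Ho_\e+\lambda$ is positive with a bounded inverse, and
\[
(\Ho_\e+\lambda)^{-1}\le(\Ho_0+\lambda)^{-1}+\frac{C}{\lambda\log\lambda}.
\]
\end{proposition}

\begin{proof}
Define $\So:L^2(\R^8)\to L^2(\R^8)^6$ by $\So v:=(V_b^{1/2}v)_b$, so that $\Ho_\e=\Ho_0-\beta\So^*\So$. For $b=\{i,j\}$ and $w=y_i-y_j$, the operator $\Ho_0$ is the sum of $-\Delta_w$ and a nonnegative operator in the remaining variables. Hence $\Go\le(\lambda-\Delta_w)^{-1}$ and $\Go^2\le(\lambda-\Delta_w)^{-2}$. The Schur test with the function $R_\e^{1/2}$, and the bound of a norm by a trace, give respectively
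\[
\|V_b^{1/2}\Go V_b^{1/2}\|\le\|G_\lambda*R_\e\|_\infty,\qquad
\|V_b^{1/2}\Go\|^2\le\int_{\R^2}\frac{\mathrm{d}k}{(2\pi)^2(|k|^2+\lambda)^2}=\frac1{4\pi\lambda}.
\]
Consider the $6\times6$ operator matrix $\beta^{-1}-\So\Go\So^*$. By Lemma~\ref{l.diag} its diagonal entries are at least $\log\lambda/8\pi$, and by \eqref{e.off} the others are bounded. So the matrix is at least $\log\lambda/16\pi$ when $\lambda\ge\lambda_1$. It follows that $\beta\|\So\Go^{1/2}\|^2<1$, so $\Ho_\e+\lambda$ is positive with a bounded inverse. The resolvent identity
\[
(\Ho_\e+\lambda)^{-1}=\Go+\Go\So^*\big(\beta^{-1}-\So\Go\So^*\big)^{-1}\So\Go
\]
now gives the claim.
\end{proof}

Call a function on $\R^8$ \emph{antisymmetric} if it changes sign under $y_1\leftrightarrow y_2$ and also under $y_3\leftrightarrow y_4$. The oscillator $\Ho_0+|y|^2/8$ has frequency $\frac12$ and ground state energy $2$. An antisymmetric function is odd in $y_1-y_2$ and in $y_3-y_4$, so on such functions the oscillator is at least $3$. Part of this gap survives the interaction.

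\begin{lemma}\label{l.gap}
There is $\sigma_0>0$ such that, for $\e^2\le\sigma\le\sigma_0$, as quadratic forms on antisymmetric functions,
\[
\Ho_\e+\frac{|y|^2}{8\sigma^2}\ge\frac5{2\sigma}.
\]
\end{lemma}

\begin{proof}
Let $F_\eta(E):=((E+1)^{-1}+\eta)^{-1}$. This is bounded, increases to $E+1$ as $\eta\downarrow0$, and is at least $\frac12\min\{E+1,1/\eta\}$. We claim that, for some $\eta_0>0$,
\begin{equation}\label{e.osc}
F_{\eta_0}(\Ho_0)+|y|^2/8\ge7/2\qquad\text{on antisymmetric functions}.
\end{equation}
If not, there are $\eta_j\downarrow0$ and antisymmetric unit vectors $v_j$ on which $F_{\eta_j}(\Ho_0)+|y|^2/8$ has energy below $7/2$. The sequences $|v_j|^2$ and $|\hat v_j|^2$ are tight, so a subsequence converges in $L^2$ to an antisymmetric unit vector $v$. For each fixed $\eta$, Fatou's lemma gives $\ip{v}{(F_\eta(\Ho_0)+|y|^2/8)v}\le7/2$. Letting $\eta\downarrow0$ contradicts $\Ho_0+1+|y|^2/8\ge4$. This proves \eqref{e.osc}.

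Apply Proposition~\ref{p.res} with $\lambda=1/\sigma$, and take $\sigma_0$ so small that the error term is at most $\eta_0/\lambda$. Inversion reverses the order of positive operators, so $\sigma\Ho_\e+1\ge F_{\eta_0}(\sigma\Ho_0)$. Add $|y|^2/8\sigma$ to both sides, rescale $y$ by $\sqrt\sigma$, and use \eqref{e.osc}.
\end{proof}

\section{The determinant bound}\label{s.det}

Fix $A\ge4\pi\|\rho\|_\infty$, on which constants may depend, and note that $A\ge4$. For $\ell\in[\e,1]$, let $\Pc_\ell$ be the set of probability measures $\nu$ supported in the closed ball $B(0,\ell)$ such that
\[
\nu(B(x,\e))\le A(\e/\ell)^2\qquad\text{for all }x .
\]
Covering by balls of radius $\e$ gives $\nu(B(x,u))\le C(u/\ell)^2$ for $u\ge\e$. Summing over dyadic $u$, we get
\begin{equation}\label{e.Pl}
\En(\nu)\le C/\ell,\qquad a(\nu)\le|\log\ell|+C\qquad\text{for }\nu\in\Pc_\ell .
\end{equation}

\begin{proposition}\label{p.det}
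There is $\ell_*>0$ such that, for $\e\le\ell\le\ell_*$, $\ell\le t\le T$ and $\nu,\nu'\in\Pc_\ell$, the determinant
\[
D:=\mu^\nu_t(f)\,W^{\nu'}_\ell-\mu^{\nu'}_t(f)\,W^\nu_\ell
\]
satisfies $\E D^2\le C\ell^{1/2}|\log\ell|$.
\end{proposition}

\begin{proof}
For $s>0$ we identify $\mu^\nu_s$ with its density. Put
\[
\omega_s:=\mu^\nu_s\otimes\mu^{\nu'}_s-\mu^{\nu'}_s\otimes\mu^\nu_s,\qquad u_s(y):=\E\big[\omega_s(y_1,y_2)\,\omega_s(y_3,y_4)\big].
\]
The function $u_s$ is antisymmetric. By \eqref{e.replica}, $u_s=e^{-s\Ho_\e}u_0$, where $u_0=\omega_0\otimes\omega_0$ is a signed measure.

By the Markov property, $\mu^\nu_t(f)=\mu^\nu_\ell(F)$, where the random function $F$ depends only on the noise after time $\ell$ and not on $\nu$. Thus $D=\iint F(y_1)\,\omega_\ell(y_1,y_2)\dd y_1\dd y_2$, and
\begin{equation}\label{e.D2}
\E D^2=\int_{\R^8}u_\ell(y)\,\E[F(y_1)F(y_3)]\dd y\le C\int_{\R^8}|u_\ell(y)|\,\big(1+\Gamma_T(y_1-y_3)\big)\dd y .
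\end{equation}

Set $\sigma(s):=s+4\ell^2$ and $v_s(y):=e^{|y|^2/4\sigma(s)}u_s(y)$. The kernel of $e^{-s\Ho_\e}$ is at most $e^{6\beta R_\e(0)s}$ times the free heat kernel, and the potential is smooth with bounded derivatives. So, for fixed $\e$, the function $v_s$ and its derivatives have Gaussian decay in $y$, locally uniformly in $s>0$. We may therefore differentiate $\|v_s\|^2_{L^2}$ and integrate by parts. The time derivative of the weight contributes the potential $|y|^2/4\sigma^2$, and its gradient contributes $-|y|^2/8\sigma^2$. Take $5\ell_*\le\sigma_0$. For $s\le\ell$, Lemma~\ref{l.gap} gives
\begin{equation}\label{e.energy}
\frac{\mathrm{d}}{\mathrm{d}s}\|v_s\|_{L^2}^2=-2\Big\langle v_s,\Big(\Ho_\e+\frac{|y|^2}{8\sigma(s)^2}\Big)v_s\Big\rangle\le-\frac5{\sigma(s)}\|v_s\|_{L^2}^2 .
\end{equation}

We start this inequality at $s=\e^2$. For $x\in\R^2$, $|z|\le\ell$ and $\e\le\ell$,
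\[
\hk_{\e^2}(x-z)=2\hk_{2\e^2}(x-z)\,e^{-|x-z|^2/4\e^2}\le C\hk_{2\e^2}(x-z)\,e^{-|x|^2/8\ell^2}.
\]
Since $\hk_{2\e^2}*\nu\le C\ell^{-2}$ for $\nu\in\Pc_\ell$, and $\beta R_\e(0)\e^2\le C$, we get $|u_{\e^2}(y)|\le C\ell^{-8}e^{-|y|^2/8\ell^2}$. As $\sigma\ge4\ell^2$, this implies $\|v_{\e^2}\|_{L^2}\le C\ell^{-4}$. Integrating \eqref{e.energy},
\[
\|v_\ell\|_{L^2}\le C\ell^{-4}\big(\sigma(\e^2)/\sigma(\ell)\big)^{5/2}\le C\ell^{-3/2}.
\]
Finally, Lemma~\ref{l.two}(a) gives $\Gamma_T(x)\le C\log(1+1/|x|)$. Since $\ell\le\sigma(\ell)\le5\ell$, the function $e^{-|y|^2/4\sigma(\ell)}(1+\Gamma_T(y_1-y_3))$ has $L^2(\R^8)$ norm at most $C\ell^2|\log\ell|$. The Cauchy--Schwarz inequality in \eqref{e.D2} finishes the proof.
\end{proof}

\section{The lower tail}\label{s.tail}

We first bound the lower tail of $W^\nu_t$ when $t$ is comparable to the natural time scale $r(\nu)^2$, and then iterate.

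\begin{lemma}\label{l.corr}
For $M,q\ge1$, every probability measure $\nu$, and $t\le\min\{T,Mr(\nu)^2\}$, we have $\|\log_-W^\nu_t\|_q\le C(M,q)$.
\end{lemma}

\begin{proof}
Write $r=r(\nu)$ and $W=W^\nu_t$. In this proof constants may depend on $M$. It suffices to show that, for all integers $N\ge2$,
\begin{equation}\label{e.tailN}
\P\big(\log W<-CN^6\big)\le e^{-cN/\log N}.
\end{equation}
Let $w:=r/(32N^2)$, and let $\varphi$ be supported in $B(0,r_\varphi)$.

Suppose first that $w\le(4r_\varphi+1)\e$. Then $\beta R_\e(0)t\le Cr^2/\e^2\le CN^4$. By Jensen's inequality, $\log W\ge\EB_\nu\log e_t(B)$. The latter is Gaussian, with mean $-\frac12\beta R_\e(0)t$ and variance at most $\beta R_\e(0)t$. This gives \eqref{e.tailN}.

Now suppose that $w>(4r_\varphi+1)\e$. For a uniformly random unit vector $\mathbf n$, the event $|z\cdot\mathbf n|\le w$ has probability at most $\min\{1,w/|z|\}\le2w/(|z|+\e)$. So we can fix $\mathbf n$ such that
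\[
(\nu\otimes\nu)\big(|(x-y)\cdot\mathbf n|\le w\big)\le2w\,\En(\nu)\le(4N)^{-2}.
\]
The projection of $\nu$ along $x\mapsto x\cdot\mathbf n$ thus gives mass at most $1/4N$ to each closed interval of length $w$. Sweep the line from the left. Alternately take the shortest interval of mass at least $1/2N$, and skip an interval of length $w$. Each round uses mass at most $1/N$. We obtain intervals $I_1<\cdots<I_N$, each of mass at least $1/2N$, separated by gaps of length $w$. Let $\nu_i$ be $\nu$ conditioned on $x\cdot\mathbf n\in I_i$. Then $\En(\nu_i)\le4N^2/r$.

Put $V:=4/w$ and $\mathbf v_i:=2iV\mathbf n$, and consider the event
\[
\mathcal C:=\big\{|(B_s-B_0)\cdot\mathbf n|\le w/4+Vs\ \text{ for all }s\le t\big\}.
\]
Its probability is at least $1-2e^{-2}>\frac12$. Define
\[
X_i:=\EB_{\nu_i}\big[\ind_{\mathcal C}\;e_t\big((B_s+\mathbf v_is)_{s\ge0}\big)\big],\qquad i=1,\ldots,N .
\]
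The paths that contribute to two different $X_i$ are at distance at least $w/2>2r_\varphi\e$ at every time. Hence the $X_i$ are independent. We have $\E X_i\ge\frac12$. A common drift does not change the right side of \eqref{e.replica}, so $\E X_i^2\le\E(W^{\nu_i}_t)^2$. This is at most $C\log N$, by Lemma~\ref{l.two}(a) with $\tau=\min\{T,Mr^2\}$. The Paley--Zygmund inequality gives $\P(X_i\ge\frac14)\ge c/\log N$, so
\[
\P\big(\max_iX_i<\tfrac14\big)\le e^{-cN/\log N}.
\]
On $\mathcal C$, the Cameron--Martin density of the drift satisfies
\[
\exp\big(-\mathbf v_i\cdot(B_t-B_0)-\tfrac12|\mathbf v_i|^2t\big)\ge\exp\big(-CN-CN^2t/w^2\big)\ge e^{-CN^6}.
\]
Therefore $W\ge\frac1{2N}e^{-CN^6}\max_iX_i$, and \eqref{e.tailN} follows.
\end{proof}

\begin{proposition}\label{p.tail}
Let $\nu$ be any probability measure and let $t\le T$.
\begin{enumerate}[label=(\alph*),leftmargin=22pt]
\item For $\eta\in(0,1)$ and $q\ge2$, we have $\big\|\big(\log_-W^\nu_t-\eta\,a(\nu)\big)_+\big\|_q\le C(\eta,q)$.
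\item For $\gamma\in(0,\frac12)$, we have $\|\log W^\nu_t\|_2\le C(\gamma)\,(1+a(\nu))^\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
The disorder is weak at small scales. So, when the polymer is run for a time slightly longer than $r(\nu)^2$, its mass changes little while its endpoint becomes smoother. We repeat this until the endpoint is smooth at a fixed scale.

\smallskip\emph{Step 1: one move.}
Let $p:=2q+4$, and define $M$ by $\frac\eta2\log M=4+\log(1+2C_0)$, with $C_0$ from Lemma~\ref{l.two}(b). Let $r_0\le1/e$ be a small constant with $2Mr_0\le1/\lambda_0$. Consider a probability measure $\pi$ with $r(\pi)\le r_0$. Let $\tau:=Mr(\pi)^2$, let $U$ be as in Lemma~\ref{l.two}(b), and put
\[
W:=W^\pi_{U\tau},\qquad\pi^+:=\mu^\pi_{U\tau}/W,\qquad X:=\log_-W,\qquad Y:=\log_+\big(\sqrt\tau\,\En(\mu^\pi_{U\tau})\big).
\]
We have $\sqrt\tau\,\En(\pi)=\sqrt M$ and $\log(1/2\tau)\ge a(\pi)$. Lemmas~\ref{l.two}(a) and~\ref{l.corr} give
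\begin{equation}\label{e.move}
\P(W<\tfrac12)\le4\Var W\le C(M)/a(\pi),\qquad\|X\|_{p'}\le C(M,p')\quad\text{for all }p'\ge1 .
\end{equation}
In particular $\|X\|_p\le\log2+\|X\|_{2p}\,\P(W<\frac12)^{1/2p}$. By this bound and Lemma~\ref{l.two}(b), we can fix $r_0=r_0(\eta,q)$ so small that
\[
\|X\|_p\le1,\qquad\E\,e^Y\le1+2C_0 .
\]
Since $\En(\pi^+)\le\tau^{-1/2}e^{Y+2X}$ and $\tau\le1$, we have $a(\pi^+)\le a(\pi)-\frac12\log M+Y+2X$. Hence
\begin{equation}\label{e.drift}
X+\eta\big(a(\pi^+)-a(\pi)\big)\le\Xi:=3X+Y-\tfrac\eta2\log M,\qquad\E\,\Xi\le-1,\qquad\|\Xi\|_p\le C .
\end{equation}

\smallskip\emph{Step 2: iteration.}
Let $U_0,U_1,\ldots$ be independent copies of $U$. Put $s_0:=0$, $\pi_j:=\mu^\nu_{s_j}/W^\nu_{s_j}$ and $a_j:=a(\pi_j)$. Let $J$ be the first index $j$ such that
\[
r(\pi_j)>r_0\qquad\text{or}\qquad t-s_j\le2Mr(\pi_j)^2 ,
\]
and for $j<J$ put $s_{j+1}:=s_j+U_jMr(\pi_j)^2\le t$. Each move lasts at least $\e^2$, so $J\le T/\e^2$. Let $\mathscr F_j$ be generated by $U_0,\ldots,U_{j-1}$ and the noise up to time $s_j$. Given $\mathscr F_j$, on $\{j<J\}$, the next move is the one of Step 1 with $\pi=\pi_j$. Denote its variables by $W_j,X_j,\Xi_j$. Then
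\begin{equation}\label{e.prod}
W^\nu_t=W_*\prod_{j<J}W_j,\qquad W_*:=W^\nu_t/W^\nu_{s_J}.
\end{equation}
Lemma~\ref{l.corr} applies to the last factor, conditionally on $\mathscr F_J$, with $\max\{2M,T/r_0^2\}$ in place of $M$. Together with $\E W_*=1$, it gives $\|\log W_*\|_q\le C$.

\smallskip\emph{Step 3: proof of (a).}
Let $S_k:=\sum_{j<k\wedge J}(\Xi_j-\E[\Xi_j\,|\,\mathscr F_j])$. By \eqref{e.drift} and \eqref{e.prod},
\[
-\log W^\nu_t\le\eta a_0+\sum_{j<J}\Xi_j+\log_-W_*\le\eta a_0+\sup_{k\ge0}(S_k-k)+\log_-W_* .
\]
Burkholder's inequality gives $\|S_k\|_p\le C\sqrt k$. Hence
\[
\E\sup_{k\ge0}(S_k-k)^q\le\sum_{k\ge1}k^{q-p}\,\E|S_k|^p\le C\sum_{k\ge1}k^{-2}.
\]
This proves (a).

\smallskip\emph{Step 4: proof of (b).}
Use the same construction with $\eta=\frac12$ and $q=2$. Both $w-1-\log w\geq 0$ and $\log^2w$ are at most $C(w-1)^2+C\ind_{\{w<1/2\}}\log^2w$. So \eqref{e.move} and H\"older's inequality give, on $\{j<J\}$,
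\[
\big|\E[\log W_j\,|\,\mathscr F_j]\big|+\E[\log^2W_j\,|\,\mathscr F_j]\le C(\gamma)\,a_j^{\gamma-1}.
\]
Put $\Sigma:=\sum_{j<J}a_j^{\gamma-1}$. Splitting $\sum_{j<J}\log W_j$ into a martingale and its compensator, we bound its $L^2$ norm by $C(\E\Sigma)^{1/2}+C\|\Sigma\|_2$.

By \eqref{e.drift}, $\E[a_{j+1}\,|\,\mathscr F_j]\le a_j-1$ on $\{j<J\}$. For $\alpha\in(0,1)$, concavity then gives $\E[a_{j+1}^\alpha\,|\,\mathscr F_j]\le a_j^\alpha-\alpha a_j^{\alpha-1}$. Summing,
\[
\E\Big[\sum_{j\le i<J}a_i^{\alpha-1}\,\Big|\,\mathscr F_j\Big]\le a_j^\alpha/\alpha\qquad\text{on }\{j\le J\}.
\]
Taking $\alpha=\gamma$ gives $\E\Sigma\le a_0^\gamma/\gamma$. Taking $\alpha=\gamma$ and then $\alpha=2\gamma$ gives
\[
\E\Sigma^2\le\frac2\gamma\,\E\sum_{j<J}a_j^{2\gamma-1}\le\frac{a_0^{2\gamma}}{\gamma^2}.
\]
With \eqref{e.prod}, this proves (b).
\end{proof}

\section{Comparison of scales}\label{s.cmp}

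In this section $\e\le\ell\le\ell_*$ and $\ell\le t\le T$, with $\ell_*$ small. Call an event \emph{rare} if, for every $q$, its probability is at most $C(q)|\log\ell|^{-q}$. Write $X\approx X'$ if, for every $q$, we have $\|X-X'\|_2\le C(q)|\log\ell|^{-q}$. By the Cauchy--Schwarz inequality, $X\approx X'$ whenever both of the following hold:
\begin{equation}\label{e.crit}
\|X\|_4+\|X'\|_4\le C|\log\ell|,\qquad |X-X'|\le C\ell^{c}\ \text{ outside a rare event}.
\end{equation}
Combine Proposition~\ref{p.tail}(a), for $\eta=1/80$, with \eqref{e.Pl} and $\E W^\nu_s=1$. For $\nu\in\Pc_\ell$ and $s\le T$, we get
\begin{equation}\label{e.logW}
\|\log W^\nu_s\|_4\le C|\log\ell|,\qquad\{W^\nu_s<\ell^{1/40}\}\ \text{is rare}.
\end{equation}
Note also that $c\,W^\nu_t\le\mu^\nu_t(f)\le C\,W^\nu_t$, because $h_0$ is bounded.

\begin{lemma}\label{l.local}
Let $\nu,\nu'\in\Pc_\ell$. There is a centered stationary field $L$ on $\R^2$ such that $\|L(x)\|_2\le C|\log\ell|$, the variables $L(x)$ and $L(x')$ are independent for $|x-x'|>3\ell^{1/4}$, and, uniformly in $x$,
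\[
h^\nu_\e(t,x)-h^{\nu'}_\e(t,x)\approx L(x).
\]
\end{lemma}

\begin{proof}
The estimates below are invariant under translations, so we state them at $x=0$. With $D$ as in Proposition~\ref{p.det},
\[
\frac{\mu^\nu_t(f)}{\mu^{\nu'}_t(f)}\Big/\frac{W^\nu_\ell}{W^{\nu'}_\ell}=1+\frac{D}{\mu^{\nu'}_t(f)\,W^\nu_\ell}.
\]
By that proposition, $\{|D|>\ell^{1/8}\}$ is rare. By \eqref{e.logW}, the last denominator is at least $c\ell^{1/20}$ outside a rare event. So \eqref{e.crit} gives
\begin{equation}\label{e.step1}
\log\mu^\nu_t(f)-\log\mu^{\nu'}_t(f)\approx\log W^\nu_\ell-\log W^{\nu'}_\ell .
\end{equation}

Next we localize in space. Let
\[
\widetilde W^\nu(x):=\EB_{\nu_x}\Big[e_\ell(B)\,;\ \sup_{s\le\ell}|B_s-x|\le\ell^{1/4}\Big],\qquad
\Lambda^\nu(x):=\log\max\{\widetilde W^\nu(x),\ell\}.
\]
The difference $W^\nu_\ell-\widetilde W^\nu(0)$ is nonnegative, with mean at most $C\exp(-c\ell^{-1/2})$. Thus, outside a rare event, it is at most $\ell^2$ while $W^\nu_\ell\ge2\ell$. Also $\log\ell\le\Lambda^\nu(0)\le\log_+W^\nu_\ell$. So \eqref{e.crit} gives $\log W^\nu_\ell\approx\Lambda^\nu(0)$, and likewise for $\nu'$.

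Put $\Lambda:=\Lambda^\nu-\Lambda^{\nu'}$. This field is stationary, and $\Lambda(x)$ depends only on the noise within distance $\ell^{1/4}+r_\varphi\e$ of $x$. By \eqref{e.FK} and \eqref{e.step1},
\begin{equation}\label{e.step2}
\log Z_\e(t,\nu_x)-\log Z_\e(t,\nu'_x)\approx\Lambda(x).
\end{equation}
The law of $\Lambda$ depends neither on $t$ nor on $h_0$. Taking expectations in \eqref{e.step2}, with $t=1$ and $h_0=0$, gives $m_\e(\nu)-m_\e(\nu')\approx\E\Lambda(0)$. The lemma follows with $L:=\Lambda-\E\Lambda(0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.compare}]
Let $\nu,\nu'$ and $L$ be as in Lemma~\ref{l.local}. The kernel of $(1-\Delta)^{-\kappa}$ is positive and at most $C|x|^{2\kappa-2}$. Hence
\[
\E\|\chi L\|_{H^{-\kappa}}^2\le C|\log\ell|^2\int_{|z|\le3\ell^{1/4}}|z|^{2\kappa-2}\dd z\le C|\log\ell|^2\ell^{\kappa/2}.
\]
Similarly, $\E\ip{L}{\phi}^2\le C|\log\ell|^2\ell^{1/2}\|\phi\|_{L^2}^2$. We bound the error term of Lemma~\ref{l.local} by using $\|\cdot\|_{H^{-\kappa}}\le\|\cdot\|_{L^2}$ in the first case and Minkowski's inequality in the second. This gives, for every $q$,
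\begin{equation}\label{e.one}
\begin{split}
\big(\E\|\chi\,(h^\nu_\e-h^{\nu'}_\e)(t,\cdot)\|_{H^{-\kappa}}^2\big)^{1/2}&\le C|\log\ell|^{-q-1},\\
\big\|\ip{(h^\nu_\e-h^{\nu'}_\e)(t,\cdot)}{\phi}\big\|_2&\le C|\log\ell|^{-q-1}\|\phi\|_{L^1}+C\ell^{1/5}\|\phi\|_{L^2}.
\end{split}
\end{equation}

Now let $\ell_j:=2^{-j}\ell$, and let $k$ be the largest index with $\ell_k\ge\max\{\ell',\e\}$. For $j<k$, both $\rho_{\ell_j}$ and $\rho_{\ell_{j+1}}$ belong to $\Pc_{\ell_j}$. Both $\rho_{\ell_k}$ and $\rho_{\ell'}$ belong to $\Pc_{\ell_k}$. Indeed, if $\ell'\ge\e$ then $\ell'>\ell_k/2$, and if $\ell'<\e$ then $A(\e/\ell_k)^2\ge1$. Apply \eqref{e.one} to each of these $k+1$ pairs and add. Since $\sum_j|\log\ell_j|^{-q-1}\le C|\log\ell|^{-q}$ and $\sum_j\ell_j^{1/5}\le C\ell^{1/5}$, we obtain \eqref{e.cmp1} and \eqref{e.cmp2}.
\end{proof}

\section{Identification of the limit}\label{s.limit}

We may assume that $\kappa<1$, and that $T$ exceeds all the times considered. Put $\hh^\ell_t:=\log\SHF^\ell_t-m(\ell)$.

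\subsection{Proof of Theorem~\ref{t.main}(a)--(b)}
By the result of \cite{Tsai} recalled in the introduction, the measures $Z_\e(t_i,x)\dd x$ converge jointly in law to $\SHF_{t_i}$. Here $f$ need not have compact support, but the error made by truncating it is small in mean, uniformly in $\e$, because both flows have the heat kernel as their mean. Along any sequence $\e\to0$, we may realize this convergence almost surely by Skorokhod's theorem.

Fix a small $\ell>0$. Then $Z_\e(t_i,(\rho_\ell)_x)\to\SHF^\ell_{t_i}(x)$ almost surely, for every $x$. By \eqref{e.logW}, the logarithms are bounded in $L^4(\P)$, uniformly in $x$ and in $\e\le\ell$. So the limits are positive almost surely, and the logarithms converge in $L^2(\P)$. The case $t=1$, $h_0=0$ shows that $m_\e(\rho_\ell)\to m(\ell)$. By dominated convergence in $x$,
\begin{equation}\label{e.fixed}
\E\big\|\chi\,\big(h^\ell_\e(t_i,\cdot)-\hh^\ell_{t_i}\big)\big\|_{L^2}^2\longrightarrow0\qquad\text{as }\e\to0 .
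\end{equation}

We can now let $\e\to0$ in Theorem~\ref{t.compare}, for $0<\ell'\le\ell$. By \eqref{e.cmp1}, the family $\chi\hh^\ell_t$ is Cauchy in $L^2(\P;H^{-\kappa})$ as $\ell\to0$, for every $\chi$. This defines $\hh_t$. If $\tilde\rho$ is another averaging kernel, enlarge $A$ so that $\rho_\ell$ and $\tilde\rho_\ell$ both lie in $\Pc_\ell$. Then \eqref{e.one} shows that the two limits agree. This proves (a).

For (b), write
\[
h_\e(t_i,\cdot)-c_\e-\hh_{t_i}=(h^0_\e-h^\ell_\e)(t_i,\cdot)+\big(h^\ell_\e(t_i,\cdot)-\hh^\ell_{t_i}\big)+\big(\hh^\ell_{t_i}-\hh_{t_i}\big).
\]
Let $\e\to0$ and then $\ell\to0$. The three terms vanish in $H^{-\kappa}_{\mathrm{loc}}$, in probability, by \eqref{e.cmp1}, \eqref{e.fixed} and (a) respectively. \qed

\subsection{Proof of Theorem~\ref{t.main}(c)}
Letting $\e\to0$ and then $\ell'\to0$ in \eqref{e.cmp2}, we get, for every $q$ and every $\psi\in C_c^\infty(\R^2)$,
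\begin{equation}\label{e.rate}
\big\|\ip{\hh_t-\hh^\ell_t}{\psi}\big\|_2\le C(q)|\log\ell|^{-q}\|\psi\|_{L^1}+C\ell^{1/5}\|\psi\|_{L^2}.
\end{equation}
Take $\psi=\phi_u$ and $\ell=u^5$. The right side is then bounded as $u\to0$. By Proposition~\ref{p.tail}(b) and \eqref{e.Pl}, we have $\|\hh^\ell_t(x)\|_2\le C(\gamma)|\log\ell|^\gamma$ for every $\gamma\in(0,\frac12)$. This proves the upper bound in (c).

To prove nondegeneracy, we correlate the height with a linear observable. Choose nonnegative, nonzero $g,g'\in C_c(\R^2)$ such that $g'\le f$, and $g\le\phi*\rho_\ell$ for all small $\ell$. In the notation of \eqref{e.FK}, set
\[
Y:=\int g(z)\,\EB_z\big[e_t(B)g'(B_t)\big]\dd z,\qquad A_x:=Z_\e(t,(\rho_\ell)_x).
\]
By Proposition~\ref{p.res}, $\E Y^4=\ip{g^{\otimes4}}{e^{-t\Ho_\e}g'^{\otimes4}}\le C$. By Lemma~\ref{l.two}(a), $\E A_x^2\le C|\log\ell|$. As $\e\to0$, the variance of $Y$ converges to the integral of $g^{\otimes2}$ and $g'^{\otimes2}$ against a strictly positive kernel; see \cite{BC}, or \cite[Theorem~1.1 and Section~2.1]{GQT}. By \eqref{e.replica}, the weights of any two paths have nonnegative covariance. Therefore, for small $\e$,
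\begin{equation}\label{e.cov}
\int\phi(x)\Cov(A_x,Y)\dd x\ge\Var Y\ge c .
\end{equation}

Tilting $\P$ by $e_t(X)$, for a fixed path $X$, shifts the noise by a nonnegative function. This shift increases $A_x$. Averaging over $X$, we see that $\Cov(F(A_x),Y)\ge0$ for every increasing $F$ with $F(A_x)\in L^2(\P)$. Take $F(w)=\log w-\min\{w,K\}/K$, where $K>0$. Using $(w-K)_+\le K^{-1/2}w^{3/2}$ and H\"older's inequality, we get
\[
K\Cov(\log A_x,Y)\ge\Cov(A_x,Y)-\E\big[(A_x-K)_+Y\big]\ge\Cov(A_x,Y)-CK^{-1/2}|\log\ell|^{3/4}.
\]
Let $K$ be a large multiple of $|\log\ell|^{3/2}$, and integrate against $\phi$. By \eqref{e.cov},
\[
\Cov\big(\ip{h^\ell_\e(t,\cdot)}{\phi},Y\big)\ge c|\log\ell|^{-3/2}.
\]
Since $\Var Y\le C$, it follows from \eqref{e.fixed} that $\ip{\hh^\ell_t}{\phi}$ has standard deviation at least $c|\log\ell|^{-3/2}$. For small $\ell$, this exceeds the right side of \eqref{e.rate} with $q=2$ and $\psi=\phi$. Hence $\Var\ip{\hh_t}{\phi}>0$. \qed

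\end{document}
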